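\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{times}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\vol}{\widehat{\operatorname{vol}}}
\newcommand{\RG}{R\Gamma}
\renewcommand{\epsilon}{\varepsilon}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{sorite}[thm]{Sorite}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qn}[thm]{Question}
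\numberwithin{equation}{section}

\begin{document}

\title[Multipliers of small height]{Multipliers of small height and tight closure over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the tight closure of Hochster and Huneke to finitely generated $\Z$-algebras, by means of multipliers of arbitrarily small height in the absolute integral closure. The resulting closure is tight closure in prime characteristic, is persistent, is trivial on regular rings, captures colons and satisfies the Brian\c{c}on--Skoda theorem. The key point is a vanishing theorem in Arakelov geometry: on an arithmetic variety, every higher cohomology class of a semiample line bundle is killed, after an alteration, by a divisor that is arbitrarily small at all places at once, the archimedean one included.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

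\subsection{}
Tight closure was introduced by M.~Hochster and C.~Huneke \cite{HH1}. Let $I$ be an ideal of a noetherian domain $R$ of characteristic $p$, and let $R^+$ be the integral closure of $R$ in an algebraic closure of its fraction field. An element $u$ of the tight closure $I^*$ satisfies $c^{1/p^e}u\in IR^+$ for some $c\ne0$ and all $e$, so it is pushed into $IR^+$ by ``arbitrarily small'' multipliers. For complete local domains this characterizes $I^*$, smallness being measured by a valuation \cite{HH2}.

The applications rest on five properties (see \cite{Sm}): triviality on regular rings, capture of contractions from finite extensions, capture of colons, the Brian\c{c}on--Skoda theorem, and persistence. It has been a standing problem to extend the theory to rings that contain no field. The description by small multipliers is a natural starting point, since it makes no mention of Frobenius.

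\subsection{}
Since big Cohen--Macaulay algebras became available in mixed characteristic \cite{An}, the \emph{local} problem has received several answers. These include R.~Heitmann's extended plus closure \cite{He}\cite{HM}, its variant in \cite{J}, and the closure defined by the $p$-adic completion of $R^+$, which is Cohen--Macaulay by a theorem of B.~Bhatt \cite{Bh2} (see also \cite{RVS}). These theories work at one prime $p$ at a time, and up to errors divisible by $p^n$. In characteristic zero one reduces modulo $p$, or uses resolutions \cite{EMRS}. Another approach, without multipliers, is \cite{Br}.

Such operations can be imposed at each closed point of a ring of finite type over $\Z$. They do not produce an equation $cu\in IR^+$ with a small multiplier $c$. The difficulty is already present at the primes of residue characteristic zero, where a trace argument rules out $c=1$. P.~Roberts, A.~Singh and V.~Srinivas \cite{RSS} asked for multipliers of small valuation there, and found some in graded situations, for classes in $H^2_\fm$.

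\subsection{}\label{aim}
The aim of this article is to carry out the program of small multipliers \emph{globally over $\Z$}. We measure multipliers by a height, which involves all places at once.

By a \emph{place} of a ring $A$ we mean either an ultrametric multiplicative seminorm $|\ |:A\to\R_{\ge0}$, or a function $|\sigma(\ )|$ with $\sigma:A\to\C$ a homomorphism. Let $R=\Z[t_1,\dots,t_r]$ be a finitely generated domain, of any characteristic. At a place of $R^+$, put
\[
\rho=\max(1,|t_1|,\dots,|t_r|)\quad\text{(ultrametric case)},\qquad
\rho=e\,\bigl(1+\textstyle\sum|t_i|^2\bigr)^{1/2}\quad\text{(complex case)}.
\]
The \emph{height} of $c\in R^+$ is
\[
h(c)=\inf\{\delta\ge0\ :\ |c|\le\rho^{\delta}\text{ at every place of }R^+\}.
\]
For $R=\F_p[t]$ and $c\in R\setminus0$, this is the degree. For a nonzero algebraic integer, it is the logarithm of the largest modulus of a conjugate. An element of an $R^+$-module is \emph{negligible} if it is killed by nonzero elements of arbitrarily small height. This notion does not depend on the $t_i$.

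For an ideal $I$ of an arbitrary finitely generated ring $R$, let $I^\diamond$ be the set of $u\in R$ whose image in $(R/\fp)^+/I(R/\fp)^+$ is negligible for every prime ideal $\fp$.

To avoid a clash of terms, we speak of the \emph{codimension} of an ideal rather than its height. The unit ideal has infinite codimension.

\begin{thm}\label{T1}
On finitely generated $\Z$-algebras $R$, the map $I\mapsto I^\diamond$ is a closure operation with the following properties.
\begin{enumerate}
\item If $R$ is an $\F_p$-algebra, then $I^\diamond=I^*$.
\item If $R$ is regular, then $I^\diamond=I$.
\item $I^\diamond S\subset(IS)^\diamond$ for every homomorphism $R\to S$. If $R\subset S$ is a finite extension, then $IS\cap R\subset I^\diamond$.
\item If $(x_1,\dots,x_k)$ has codimension $\ge k$ modulo each minimal prime, then
\[(x_1,\dots,x_{k-1}):x_k\ \subset\ (x_1,\dots,x_{k-1})^\diamond.\]
\item $I^\diamond\subset\overline I$. If $I$ has $s$ generators, then $\overline{I^{s+k-1}}\subset(I^k)^\diamond$ for all $k\ge1$.
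\end{enumerate}
\end{thm}

Point (3) is built into the definition. The substance lies in (4) and (5), where multipliers have to be constructed. Point (4) has the following homological form.

\begin{thm}\label{T2}
Let $R$ be a finitely generated domain and let $\underline x$ be a finite sequence in $R$. For $j<\codim(\underline x)$, every element of the Koszul cohomology $H^j(\underline x;R^+)$ is negligible.
\end{thm}

The archimedean place cannot be left out of the height, since (2) would then fail for $R=\Z$. Nor can the multipliers be taken to be constants (\ref{ex}). Small height implies small valuation, simultaneously for any finite set of divisorial valuations of arbitrary residue characteristics (Lemma \ref{val}).

Our method is confined to finitely generated rings, and we do not define a closure on all noetherian rings. We also leave open whether the minimal primes suffice in the definition of $I^\diamond$ (Question \ref{q}).

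\subsection{}
We deduce these theorems from an arithmetic vanishing theorem (Theorem \ref{T3}): \emph{on an arithmetic variety polarized by $\bar L$, a class in $H^i(N)$, with $i>0$ and $N$ semiample, is killed on some alteration by an integral section of $\delta\bar L$ of supremum norm $\le1$, with $\delta$ arbitrarily small.}

For $i=1$ the class defines an affine line bundle. We find a multisection whose polar divisor has small arithmetic degree. This divisor need not be nef, but the arithmetic Hodge index theorem shows that it is still dominated by $\delta\bar L$. The case $i>1$ reduces to $i=1$ by factoring a very ample linear system into pencils.

\subsection{}
Several ingredients have a history. Multisections of the projective bundle attached to an extension were used by H.~Brenner and A.~St\"abler to produce small multipliers on curves over a field \cite{BS}. Estimating volumes by combining Fujita approximation with Siu's inequality is the method of \cite{BFJ} and \cite{Ch2}. Viewing the cohomology of a resolution as a Cohen--Macaulay complex goes back to Roberts \cite{Ro}, and underlies \cite{EMRS}. Working on the blow-up for the Brian\c{c}on--Skoda theorem comes from \cite{LT}. At primes of residue characteristic $p$ we rely on \cite{HH3}, \cite{Bh1} and \cite{Bh2}.

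\section{Preliminaries on heights.}

We collect the facts from Arakelov geometry that we need, with \cite{Mo} as general reference. We then compare heights with valuations.

\subsection{Hermitian line bundles.}

\subsubsection{}
An \emph{arithmetic variety} $Z$ is an integral scheme, projective and flat over $\Z$. Its dimension is written $n+1$. We allow hermitian $\Q$-line bundles and write them additively. Metrics are continuous and invariant under conjugation. For $\kappa\in\R$, we write $[\kappa]$ for the trivial bundle with $\|1\|=e^{-\kappa}$.

A global section is \emph{small} if its supremum norm is $\le1$. A bundle is \emph{effective} if some positive multiple has a nonzero small section.

A smoothly metrized bundle is \emph{nef} if it is nef on the fibres over $\Spec\Z$, its curvature is semipositive, and all algebraic points have height $\ge0$. We extend the word to uniform limits of such metrics. Differences of nef bundles are called \emph{integrable}. We write $\bar U\le\bar V$ if $\bar V-\bar U$ is the sum of a nef bundle and an effective one.

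The \emph{standard} bundle of an embedding $Z\subset\PP^r_\Z$ is $\sO(1)$ with $\|s\|(x)=|s(x)|/(e\|x\|_2)$. It is the sum of a nef bundle and $[1]$. Its top self-intersection is positive on every integral closed subscheme.

\subsubsection{}\label{facts}
Intersection numbers of integrable bundles are multilinear and symmetric. Pull-back by a generically finite surjection multiplies them by the degree. We use the following results.

\smallskip\noindent
(A1) \cite{CT} If $s$ is a nonzero section of $\bar U$ and $\bar X=\bar X_1\cdots\bar X_n$, then
\[
\bar U\cdot\bar X=\bar X|_{\dv(s)}-\int_{Z(\C)}\log\|s\|\ c_1(\bar X_1)\cdots c_1(\bar X_n).
\]
If the $\bar X_i$ are nef and $\bar U\le\bar V$, then $\bar U\cdot\bar X\le\bar V\cdot\bar X$.

\smallskip\noindent
(A2) \cite[Th.~4.2, Cor.~5.7]{Zh} Suppose that $Z_\Q$ is smooth, that $U$ is ample, that the local weights of $\bar U$ are plurisubharmonic, and that the heights of algebraic points have a positive lower bound. Then $\bar U$ is nef, and $H^0(Z_\Q,mU)$ is spanned by small sections for $m$ large and divisible. (Such a continuous metric is a uniform limit of smooth positive ones \cite{De}.)

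\smallskip\noindent
(A3) The arithmetic volume $\vol\ge0$ is a birational invariant, and does not decrease when an effective bundle is added. For nef $\bar U,\bar V$, one has $\vol(\bar U)=\bar U^{n+1}$ and \cite{Y1}
\[
\vol(\bar U-\bar V)\ge\bar U^{n+1}-(n+1)\,\bar U^n\cdot\bar V.
\]

\smallskip\noindent
(A4) \cite{Ch1}\cite{Y2} If $\vol(\bar U)>0$ and $\tau>0$, there is a nef $\bar P$ on a normal modification of $Z$ such that $\bar U-\bar P$ is effective and $\bar P^{n+1}\ge\vol(\bar U)-\tau$.

\smallskip\noindent
(A5) \cite[Th.~1.3]{YZ} Let $Z$ be normal, with $n\ge1$. Let $\bar X$ be a product of $n-1$ nef bundles that are big on $Z_\Q$. If $\bar U$ is integrable and $U_\Q\cdot X_\Q=0$, then $\bar U^2\cdot\bar X\le0$.

\subsection{Negligible elements.}
Let $R=\Z[t_1,\dots,t_r]$ be a domain. Let $\sX\subset\PP^r_\Z$ be the closure of $\Spec R$, with homogeneous coordinates $z_0,\dots,z_r$ and $t_i=z_i/z_0$. Put $L=\sO_\sX(1)$. In characteristic zero, $\bar L$ denotes the standard bundle, so that $\|z_0\|=1/\rho$.

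\begin{sorite}\label{sor}
\begin{enumerate}
\item The height is finite and invariant under $\operatorname{Aut}(R^+/R)$. It satisfies $h(cc')\le h(c)+h(c')$ and $h(c^k)=k\,h(c)$.
\item Let $R\subset S$ be finitely generated domains, with $R^+\subset S^+$. Then $h_S\le C\,h_R$ on $R^+$ for some constant $C$. In particular, negligibility does not depend on the generators.
\item The negligible elements of an $R^+$-module form a submodule. The modules all of whose elements are negligible form a Serre subcategory.
\end{enumerate}
\end{sorite}

\begin{proof}
We have $\rho\ge1$ at all places and $\rho\ge e$ at the complex ones. So a polynomial in the $t_i$ is bounded by a fixed power of $\rho$, and so is a root of a monic equation over $R$. The rest of (1) is clear. Applying finiteness to $t_i\in S$ gives $\rho_R\le\rho_S^{C}$, whence (2). For (3), multiply annihilators together.
\end{proof}

A valuation of $R^+$ is \emph{divisorial} if its restriction to $R$ is the order along a prime divisor of a normal scheme, projective and birational over $\Spec R$.

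\begin{lemma}\label{val}
Assume that $R$ is normal, and let $v_1,\dots,v_b$ be divisorial valuations of $R^+$. There is a constant $C$ such that every $c\in R^+\setminus0$ has a conjugate $c'$ over $R$ with $\sum v_j(c')\le C\,h(c)$.
\end{lemma}

\begin{proof}
First take one valuation $v$ and $a\in R\setminus0$. Realize $v$ by a prime divisor $E$ on a normal projective modification $\sX'$ of $\sX$, of dimension $n+1$. Let $\bar A$ be the standard bundle of a projective embedding of $\sX'$.

Let $l/k>h(a)$. The bounds at the places given by the prime divisors of $\sX'$ show that $a^kz_0^l$ is a global section of $lL$ on $\sX'$. The bounds at the complex places show that it is small. By (A1),
\[
l\,\bar L\cdot\bar A^n\ \ge\ k\,v(a)\,\bar A^n|_E,\qquad\text{with }\bar A^n|_E>0.
\]
In characteristic $p$ the same holds with ordinary intersection numbers. Hence $v(a)\le C_v\,h(a)$.

Now let $a\in R$ be the product of the $m$ roots of the minimal polynomial of $c$, counted with multiplicity. Then $h(a)\le m\,h(c)$. So the average of $\sum_j v_j$ over the roots is at most $(\sum_j C_{v_j})\,h(c)$.
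\end{proof}

\subsubsection{Prophylactic examples}\label{ex}
(1) If the complex places were omitted, nonzero integers would have height $0$. The closure of the ideal $(4)$ of $\Z$ would then contain $2$.

\smallskip\noindent
(2) Let $R=\Z[x,y,z,w]/(x^4+y^4+z^4+w^4)$ and $I=(x,y,z)$. Since $w^3\in\overline{I^3}$, Theorem \ref{T1}\,(5) provides nonzero elements $c$ of arbitrarily small height with $cw^3\in IR^+$. None of them is an algebraic number. Otherwise the normalized trace down to the normal ring $R_\Q$ would give $w^3\in IR_\Q$, which is false.

\section{Divisors of small arithmetic degree.}

If $\bar D$ is nef and has small degree, then (A3) shows that subtracting $\bar D$ costs little volume. We need this for an effective $\bar D$ that becomes nef only after adding a bundle $\bar B$ which is not small.

\subsection{Setting.}\label{set}
Let $Z$ be a normal arithmetic variety with smooth generic fibre, and with $n\ge1$. Let $\bar B$ be nef, with $B_\Q$ big and $v:=\bar B^{n+1}>0$. Let $\bar D$ be effective, and assume that
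\begin{equation}\label{hyp}
\bar D+\bar B\ \text{ is nef},\qquad \bar D\cdot\bar B^n\le\alpha v,\qquad 0<\alpha\le1.
\end{equation}
The symbol $C_n$ denotes various constants depending only on $n$.

\subsection{Change of polarization.}

\begin{lemma}\label{hodge}
Let $\bar P\le\bar B$ be a nef bundle on a normal modification of $Z$. Then
\[\bar D\cdot(\bar P+\bar B)^n\le C_n\,\alpha^{1/2^n}v.\]
\end{lemma}

\begin{proof}
Put $\bar Q=\bar P+\bar B$, so that $\bar B\le\bar Q\le2\bar B$. Put $a_j=\bar D\cdot\bar Q^j\cdot\bar B^{n-j}\ge0$. For $j<n$, consider the bilinear form
\[
q(\bar U,\bar V)=\bar U\cdot\bar V\cdot\bar Q^j\cdot\bar B^{n-1-j}
\]
on the real span of $\bar B,\bar Q,\bar D$. Put $b=q(\bar B,\bar B)$. By (A1),
\[
v\le b\le2^jv,\qquad 0\le q(\bar Q,\bar B)\le2b,\qquad q(\bar Q,\bar Q)\ge0,\qquad q(\bar D,\bar D)\ge-a_j.
\]
The last inequality holds because $\bar D$ is effective and $\bar D+\bar B$ is nef.

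By (A5), $q$ is negative semidefinite on a hyperplane. As $b>0$, it is therefore negative semidefinite on $\bar B^\perp$. The projections $D'$ and $Q'$ of $\bar D$ and $\bar Q$ to $\bar B^\perp$ satisfy
\[
-q(D',D')\le a_j^2/b+a_j,\qquad -q(Q',Q')\le4b.
\]
The Cauchy--Schwarz inequality gives
\[
a_{j+1}=\frac{a_j\,q(\bar Q,\bar B)}{b}+q(D',Q')\le2a_j+2\sqrt{a_j^2+a_jb}\le4a_j+2\sqrt{2^ja_jv}.
\]
Since $a_0\le\alpha v$ and $\alpha\le1$, induction gives $a_j\le C_n\alpha^{1/2^j}v$.
\end{proof}

\subsection{Loss of volume.}

\begin{prop}\label{loss}
In the setting of \ref{set}, let $\bar M$ be nef, with $\bar B-\bar M$ nef. Then
\[
\vol(\bar M-\bar D)\ \ge\ \bar M^{n+1}-C_n\,\alpha^{1/2^n}v.
\]
\end{prop}

\begin{proof}
Let $k\ge1$ be an integer and put $s=1/k$. Put $V_i=\vol(\bar M-is\bar D)$. We claim that
\begin{equation}\label{step}
V_{i+1}\ge V_i-C_n\,s\,\alpha^{1/2^n}v-C_n\,s^2v\qquad(0\le i<k).
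\end{equation}
This is clear if $V_i=0$. Otherwise, apply (A4) to $\bar M-is\bar D$. We get a nef $\bar P$ with $\bar P^{n+1}\ge V_i-\tau$, and $\bar P\le\bar B$.

Put $\bar U=\bar P+s\bar B$. Then $\bar P-s\bar D=\bar U-s(\bar D+\bar B)$ is a difference of nef bundles. By (A3),
\[
V_{i+1}\ge\vol(\bar P-s\bar D)\ge\bigl(\bar U^{n+1}-(n+1)s\,\bar U^n\cdot\bar B\bigr)-(n+1)s\,\bar U^n\cdot\bar D.
\]
The bracket is a polynomial in $s$ with constant term $\bar P^{n+1}$ and no linear term. Its other coefficients are bounded by $C_nv$, because $0\le\bar P^j\cdot\bar B^{n+1-j}\le v$. Moreover $\bar U^n\cdot\bar D\le(\bar P+\bar B)^n\cdot\bar D$, as $\bar D$ is effective, and this is bounded by Lemma \ref{hodge}. Letting $\tau\to0$ proves \eqref{step}.

Now sum over $i$, use $V_0=\bar M^{n+1}$, and let $k\to\infty$.
\end{proof}

\section{The arithmetic vanishing theorem.}

In this section, $\sX\subset\PP^r_\Z$ is an arithmetic variety of dimension $n+1$, and $\bar L$ is its standard bundle.

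\subsection{Statement.}\label{alt}
Fix an algebraic closure $\Omega$ of the function field. An \emph{alteration} is a projective, surjective, generically finite morphism $Y\to\sX$ with $Y$ integral, together with an embedding of the function field of $Y$ into $\Omega$. Any two alterations are dominated by a third. By resolution of singularities in characteristic zero, the normal alterations with smooth generic fibre are cofinal. Pull-backs are omitted from the notation.

\begin{defn}
An effective Cartier divisor $E$ on an alteration is \emph{$\delta$-small} if $kE=\dv(s)$, where $s$ is a nonzero small section of $l\bar L$ and $k,l$ are positive integers with $l/k\le\delta$.

A class $\eta\in H^i(Y,N)$ is \emph{evanescent} if, for every $\delta>0$, it maps to zero in $H^i(Y',N+E)$ for some alteration $Y'$ above $Y$ and some $\delta$-small $E$ on $Y'$.
\end{defn}

Small divisors are semiample, and they remain small after pull-back. The sum of a $\delta$-small divisor and a $\delta'$-small one is $(\delta+\delta')$-small.

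\begin{thm}\label{T3}
Let $Y$ be an alteration of $\sX$, and let $N$ be a semiample line bundle on $Y$. For $i>0$, every class in $H^i(Y,N)$ is evanescent.
\end{thm}

If $n=0$, then $Y$ is affine. So we assume $n\ge1$.

\subsection{Classes of degree one.}
We may assume that $Y$ is normal with smooth generic fibre. Since $N$ is semiample, a root of a pulled-back Fubini--Study metric makes it a nef bundle $\bar N$ with smooth metric. Fix a rational number $\delta\in(0,1]$.

\subsubsection{}
Represent $\eta\in H^1(Y,N)$ by an extension
\[
0\to N\to W\to\sO_Y\to0.
\]
Let $\pi:P\to Y$ be the bundle of rank one quotients of $W$, and put $H=\sO_P(1)$. Let $D\subset P$ be the section given by $W\to\sO_Y$.

The composite $N\to W\to H$ vanishes exactly on $D$. Thus $H=N+D$, and $H|_D=\sO_D$. Since $N\to H$ extends to $W$,
\begin{equation}\label{dies}
\eta\ \text{ maps to zero in }\ H^1(P,N+D).
\end{equation}
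On each fibre over $\Spec\Z$, the bundle $W$ is an extension of nef bundles. Hence $H$ is nef on the fibres.

\subsubsection{}
Cover $Y(\C)$ by finitely many open sets $U_i$, such that $1\in\sO$ has a holomorphic lift $w_i\in W$ on a neighbourhood of $\overline{U_i}$. Choose $K\ge1$ such that the sections $w_i-w_j$ of $N$ have norm $\le K$ on $U_i\cap U_j$.

Choose smooth functions $\theta_i:Y(\C)\to[-1,0]$, with $\theta_i=-1$ outside a compact subset of $U_i$, and with $\max_i\theta_i=0$ everywhere. We take the family $(U_i,w_i,\theta_i)$ stable under conjugation.

Let $\bar A$ be a positive integral multiple of a standard bundle of $Y$, so large that its local weights remain plurisubharmonic after adding any $\theta_i$. None of these choices depends on the parameter $\epsilon$ introduced next.

\subsubsection{}
Let $\epsilon\in(0,\frac12]$ be rational, and put $\lambda=2K/\epsilon$. Off $D$ we have $H=N$, so $w_i$ defines a section $T_i$ of $\pi^*N$ on $\pi^{-1}(U_i)\setminus D$. It is an affine coordinate on each fibre, and $T_i-T_j=w_i-w_j$. Put
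\[
g_i=\log^+\bigl(\|T_i\|/\lambda\bigr),\qquad g=\max_i\,(g_i+\epsilon\theta_i),
\]
where the maximum above a point $y$ is taken over those $i$ with $y\in U_i$.

Since $\log^+$ is $1$-Lipschitz, $|g_i-g_j|\le K/\lambda=\epsilon/2$. As $\max\theta_i=0$, it follows that
\begin{equation}\label{close}
g\ge0,\qquad |g-g_i|\le\epsilon/2\ \text{ above }U_i.
\end{equation}

Near a point $y\notin U_i$ we have $\theta_i=-1$, while $\theta_j>-\frac12$ for some $j$. So the index $i$ does not contribute to the maximum near $y$. Locally on $Y(\C)$, therefore, $g$ is the maximum of a fixed family of functions.

As one approaches $D$, the differences $g_j-g_i$ tend to $0$. Hence $g-g_i$ extends continuously to $D$, with value $\epsilon\max\theta_j=0$. Thus $\|1_D\|=e^{-g}$ defines a continuous metric on $\sO(D)$, and the resulting bundle $\bar D$ is effective. Put
\[
\bar N_\lambda=\bar N+[\log\lambda],\qquad
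\bar H=\bar N_\lambda+\bar D,\qquad
\bar H_\epsilon=\bar H+\epsilon\bar A,\qquad
\bar B=\bar N_\lambda+\bar A+\bar L.
\]

\begin{lemma}\label{nef}
The hermitian bundle $\bar H|_D$ is trivial, and $\bar H_\epsilon$ satisfies the hypotheses of \textup{(A2)}. In particular, $\bar D+\bar B=\bar H_\epsilon+(1-\epsilon)\bar A+\bar L$ is nef.
\end{lemma}

\begin{proof}
Near $D$, the image of $w_i$ is a frame of $H$, of norm $e^{g_i-g}$. On $D$ it is the section $1$, and its norm is $1$.

The bundle $H$ is fibrewise nef and $\pi$-ample, so $H+\epsilon A$ is ample.

Let $\nu$ be a local frame of $N$, viewed as a frame of $H$ off $D$. The corresponding weight of $\bar H$ is
\[
\max_i\Bigl(\max\bigl(\log\lambda-\log\|\nu\|_{\bar N},\ \log|T_i/\nu|\bigr)+\epsilon\theta_i\Bigr).
\]
The inner maxima are plurisubharmonic. By the choice of $\bar A$, the weights of $\bar H_\epsilon$ are plurisubharmonic off $D$. The metric is continuous, so they are plurisubharmonic across $D$ as well.

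Finally, the $\bar H$-height of an algebraic point is $0$ if the point lies on $D$. It is $\ge0$ otherwise, since $\bar N_\lambda$ is nef and $1_D$ is small. So all $\bar H_\epsilon$-heights are $\ge\epsilon$.
\end{proof}

Write $v=\bar B^{n+1}$, computed on $Y$, and $d=\int_{Y(\C)}c_1(\bar B)^n$. Since $\bar B-[1]$ is nef, we have $d\le v$. Moreover
\begin{equation}\label{log}
v=(\bar N+\bar A+\bar L)^{n+1}+(n+1)\,d\log\lambda=O\bigl(\log(1/\epsilon)\bigr).
\end{equation}

\begin{lemma}\label{deg}
On $P$, one has $\bar H_\epsilon\cdot\bar D\cdot\bar B^n\le2\epsilon v$.
\end{lemma}

\begin{proof}
Apply (A1) to the section $1_D$. By Lemma \ref{nef},
\[
\bar H_\epsilon\cdot\bar D\cdot\bar B^n=\epsilon\,\bar A\cdot\bar B^n+\int_{P(\C)}g\ c_1(\bar H_\epsilon)\,c_1(\bar B)^n.
\]
The first term is $\le\epsilon v$.

In the second term, $c_1(\bar B)^n$ is a smooth semipositive form of top degree on $Y(\C)$, of total mass $d\le v$. So it suffices to prove that $\int g\,d\mu\le\epsilon$ on each fibre $\PP^1(\C)$ of $\pi$, where the probability measure $\mu$ is the curvature of $\bar H$ on that fibre.

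Take a fibre above $U_i$. In a suitable coordinate we have $g_i=\log^+|z|$. So $dd^cg_i=\mu_i-\delta_\infty$, where $\mu_i$ is the Haar measure on the unit circle. The function $u=g-g_i$ is continuous on $\PP^1(\C)$, vanishes at $\infty$, and satisfies $dd^cu=\mu-\mu_i$. As $g_i$ vanishes on the unit circle, Green's formula gives
\[
\int g_i\,d\mu=\int g_i\,dd^cu=\int u\,dd^cg_i=\int u\,d\mu_i.
\]
By \eqref{close}, we get $\int g\,d\mu=\int u\,d\mu+\int u\,d\mu_i\le\epsilon$.
\end{proof}

\subsubsection{}
By (A2), some multiple $m\bar H_\epsilon$ has a small section $f$ that does not vanish identically on $D$. Write $\dv(f)=\sum m_jZ_j$, where the $Z_j$ are prime divisors different from $D$.

A product of $n+1$ curvature forms coming from $Y(\C)$ vanishes. So the measure $c_1(\bar D)c_1(\bar B)^n$ equals $c_1(\bar H_\epsilon)c_1(\bar B)^n$, and it is positive. Applying (A1) to $f$, and then Lemma \ref{deg}, we get
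\[
\sum_jm_j\,(\bar D\cdot\bar B^n)|_{Z_j}\ \le\ m\,\bar H_\epsilon\cdot\bar D\cdot\bar B^n\ \le\ 2m\epsilon v.
\]
Each term on the left is $\ge0$, because $1_D$ restricts to a nonzero small section on $Z_j$. The components that dominate $Y$ satisfy $\sum m_j\deg(Z_j/Y)=m$. So one of these components, say $Z$, satisfies
\[
(\bar D\cdot\bar B^n)|_Z\ \le\ 2\epsilon\,\deg(Z/Y)\,v\ =\ 2\epsilon\,(\bar B|_Z)^{n+1}.
\]

Replace $Z$ by a normal modification with smooth generic fibre, and regard it as an alteration above $Y$. Then \eqref{hyp} holds on $Z$ with $\alpha=2\epsilon$. Proposition \ref{loss}, applied to $\bar M=\delta\bar L$, gives
\[
\vol\bigl((\delta\bar L-\bar D)|_Z\bigr)\ \ge\ \deg(Z/Y)\Bigl(\delta^{n+1}(\bar L|_Y)^{n+1}-C_n(2\epsilon)^{1/2^n}v\Bigr).
\]
By \eqref{log}, the right side is positive once $\epsilon$ is small enough.

Fix such an $\epsilon$. There are positive integers $k$ and $l=k\delta$, and a nonzero small section $s'$ of $l\bar L-k\bar D$ on $Z$. Then $s=s'\cdot1_D^k$ is a small section of $l\bar L$, and $\dv(s)\ge kD$.

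Adjoin $k$-th roots of local equations of $\dv(s)$ on a finite open cover, and normalize. On the resulting alteration, $\dv(s)=kE$ with $E$ Cartier, and $E\ge D$. The divisor $E$ is $\delta$-small, and it kills $\eta$ by \eqref{dies}. This proves Theorem \ref{T3} for $i=1$.

\subsection{Classes of higher degree.}
Let $i\ge2$, and assume the theorem in degree $i-1$.

\begin{lemma}\label{pencil}
Let $\eta\in H^i(Y,N)$, with $N$ semiample. Let $G$ be a line bundle on $Y$ generated by two sections $s,t$. If $s\eta$ and $t\eta$ are evanescent, then so is $\eta$.
\end{lemma}

\begin{proof}
Choose a $\delta$-small $E$, on some $Y'$, that kills both $s\eta$ and $t\eta$. Consider the exact Koszul sequence
\[
0\to N+E\to(N+E+G)^{\oplus2}\to N+E+2G\to0.
\]
The image of $\eta$ in $H^i(Y',N+E)$ is the coboundary of a class $\xi\in H^{i-1}(Y',N+E+2G)$.

The bundle $N+E+2G$ is semiample, so some $\delta$-small $E'$ kills $\xi$. The sequence stays exact after pull-back and twisting. Hence the $2\delta$-small divisor $E+E'$ kills $\eta$.
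\end{proof}

Now let $\eta\in H^i(Y,N)$ be arbitrary. Embed $Y$ in $\PP^b_\Z$, with coordinates $a_0,\dots,a_b$, in such a way that $H^i(Y,N(1))=0$. Then every $a_j$ kills $\eta$.

Multiplication of binary linear forms is a finite surjection $(\PP^1_\Z)^b\to\PP^b_\Z$, and it pulls $\sO(1)$ back to $\sO(1,\dots,1)$. The graded ring $\bigoplus_mH^0(\sO(m,\dots,m))$ is therefore finite over $\Z[a_0,\dots,a_b]$. So for some $m\ge1$,
\begin{equation}\label{gen}
H^0(\sO(m,\dots,m))=\sum_ja_j\,H^0(\sO(m-1,\dots,m-1)).
\end{equation}

Let $Y'$ be an irreducible component of $Y\times_{\PP^b}(\PP^1)^b$ that dominates $Y$, with its reduced structure. Let $G_j$ be the pull-back to $Y'$ of $\sO(m)$ from the $j$-th factor. It is generated by the $m$-th powers $s_j,t_j$ of the two coordinates.

By \eqref{gen}, we have $\sigma_1\cdots\sigma_b\,\eta=0$ for every choice of $\sigma_j\in\{s_j,t_j\}$. Apply Lemma \ref{pencil} with descending induction on $k$. It shows that all the classes $\sigma_1\cdots\sigma_k\,\eta$ are evanescent. The case $k=0$ completes the proof of Theorem \ref{T3}.\qed

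\subsection{The affine case.}\label{aff}
Let $R$ be a finitely generated domain of any characteristic. Define alterations of $\Spec R$ as in \ref{alt}, and let $\fY$ be their inverse limit as a ringed space.

For a line bundle $M$ on one of these alterations, $H^i(\fY,M)$ is the colimit of the groups $H^i(Y,M)$ \cite[Tag 0A37]{St}. In particular $H^0(\fY,\sO)=R^+$.

\begin{cor}\label{C}
Suppose that $R$ has characteristic zero and that $M$ is globally generated. Then $H^i(\fY,M)$ is negligible for $i>0$.
\end{cor}

\begin{proof}
Let $\eta\in H^i(Y,M)$. Embed $Y$ in $\PP^a_R$, and write $M$ as the pull-back of $\sO(1)$ by a morphism $Y\to\PP^b_\Z$. The closure $\mathcal Y$ of $Y$ in $\sX\times\PP^a\times\PP^b$ is an alteration of $\sX$, and $M$ extends to it as a globally generated bundle.

The open set $Y$ is the complement of the Cartier divisor $z_0=0$. So $\eta$ is the restriction of a class in $H^i(\mathcal Y,M+l_0L)$ for some $l_0\ge0$. By Theorem \ref{T3}, this class is killed by a $\delta$-small $E$ on some $\mathcal Y'$. Write $kE=\dv(s)$, with $s$ a small section of $l\bar L$ and $l/k\le\delta$.

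Choose $c\in\Omega$ with $c^k=s/z_0^l$. We may assume that $\mathcal Y'$ is normal and that its function field contains $c$. On the part $Y'$ above $\Spec R$, the function $c$ is regular with divisor $E$. So $c\in R^+$ and $c\eta=0$.

It remains to bound the height of $c$. A place of $R^+$ gives a point of $\Spec H^0(Y',\sO)$ with values in a valued field. After a finite extension of that field, this point lifts to $Y'$. In the complex case, $|c|^k\rho^{-l}=\|s\|\le1$. In the ultrametric case, the point extends to the valuation ring, because $\mathcal Y'$ is proper over $\Z$. There $L$ is generated by a coordinate $z_j$ with $|z_j/z_0|=\rho$, and $s/z_j^l$ is integral. In both cases $|c|\le\rho^{l/k}$, so $h(c)\le\delta$.
\end{proof}

\section{Tight closure over $\Z$.}

\subsection{}\label{known}
Let $R$ be a finitely generated domain. Put $C=\RG(\fY,\sO)$, an object of the derived category of $R^+$-modules, and form the triangle
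\begin{equation}\label{tri}
R^+\to C\to Q,\qquad Q=\tau_{\ge1}C.
\end{equation}
We use the following theorems.

\smallskip\noindent
(B1) \cite[Th.~1.5]{Bh1} Let $Y$ be proper over a noetherian $\F_p$-algebra. There is a finite surjection $Y'\to Y$ that kills $H^{>0}(Y,\sO)$.

\smallskip\noindent
(B2) \cite[Th.~3.1]{Bh2} Let $Y\to\Spec A$ be a proper morphism of noetherian schemes without $p$-torsion. There is a finite surjection $Y'\to Y$ such that $\RG(Y,\sO/p)\to\RG(Y',\sO/p)$ factors through $H^0(Y',\sO)/p$.

\smallskip\noindent
(B3) \cite{HH3}, \cite[Th.~1.1]{Bh2}, \cite[\S2]{BM} Let $A$ be an excellent local domain of residue characteristic $p$. Every system of parameters of $A/p$ is a regular sequence on $A^+/p$. The $p$-adic completion of $A^+$ is a balanced big Cohen--Macaulay algebra. In particular, it is faithfully flat over $A$ when $A$ is regular.

\subsection{Descent along projective surjections.}
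The cohomology of $Q$ is negligible. This is Corollary \ref{C} in characteristic zero, and in characteristic $p$ we have $Q=0$ by (B1).

Let $F$ be a bounded complex of finite free $R$-modules. By Sorite \ref{sor}\,(3), the cohomology of $F\otimes Q$ is negligible. So \eqref{tri} shows that
\begin{equation}\label{ker}
\ker\bigl(H^j(F\otimes R^+)\to H^j(F\otimes C)\bigr)\quad\text{is negligible.}
\end{equation}

\begin{prop}\label{desc}
Suppose that $\eta\in H^j(F)$ maps to zero in $H^j(F\otimes C)$. Then, for every prime $\fp$, its image in $H^j(F\otimes(R/\fp)^+)$ is negligible.
\end{prop}

\begin{proof}
The class $\eta$ dies in $H^j(Y,F\otimes\sO_Y)$ for some alteration $Y$. Take a closed point of the fibre of $Y$ at $\fp$. Its closure is an alteration of $\Spec R/\fp$, and the image of $\eta$ dies on it. Apply \eqref{ker} to $R/\fp$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}.}
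In view of \eqref{ker}, it suffices to prove the following.

\begin{prop}\label{CM}
For every finite sequence $\underline x$ in $R$, one has $H^j(\underline x;C)=0$ for $j<\codim(\underline x)$.
\end{prop}

\begin{proof}
Let $\fp$ be a prime of codimension $d$. We first show that $\RG_\fp(C_\fp)$ has no cohomology in degrees $<d$.

$a)$ Suppose that $\fp\cap\Z=0$. Let $Y$ be an alteration with $Y_\Q$ smooth. By duality, $H^j_\fp(\RG(Y,\sO)_\fp)$ is the Matlis dual of $H^{d-j}(Y_\Q,\omega_{Y_\Q})_\fp$. For $j<d$ this vanishes, by the Grauert--Riemenschneider theorem \cite{GR}. Now pass to the colimit over $Y$.

$b)$ Suppose that $\fp$ contains a prime number $p$. By (B3), $H^j_\fp(R^+_\fp)=0$ for $j<d$. So it is enough to see that $\RG_\fp(Q_\fp)=0$. If $R$ has characteristic $p$, then $Q=0$. Otherwise, note that every finite surjection onto an alteration is dominated by an alteration. Hence (B2) shows that $R^+/p\to C\otimes^{\mathbf L}\Z/p$ is an isomorphism. So $p$ acts invertibly on $Q$, and $\RG_\fp(Q_\fp)=0$.

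Now let $K$ be the Koszul complex of $\underline x$, placed in degrees $\ge0$. Let $j$ be the least degree, if there is one, with $H^j(K\otimes C)\ne0$. Let $\fp$ be an associated prime of this $R$-module. Then $\fp\supset(\underline x)$, and
\[
H^j\bigl(K\otimes\RG_\fp(C_\fp)\bigr)=H^0_\fp\bigl(H^j(K\otimes C)_\fp\bigr)\ne0.
\]
By the first part, $j\ge\codim\fp\ge\codim(\underline x)$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}.}
By Sorite \ref{sor}\,(3), $I^\diamond$ is an ideal, and $(I^\diamond)^\diamond=I^\diamond$. It contains $I$ and increases with $I$. So $\diamond$ is a closure operation.

We shall use the following consequence of Lemma \ref{val}.

\smallskip\noindent
$(\ast)$ \emph{Let $R$ be a normal domain, let $u\in I^\diamond$, and let $v$ be a divisorial valuation of $R^+$. Then $cu\in IR^+$ for nonzero elements $c$ with $v(c)$ arbitrarily small.}

\smallskip\noindent
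Indeed, the relation $cu\in IR^+$ is preserved by conjugation over $R$.

\subsubsection{Point \textup{(3)}}
Let $\mathfrak q$ be a prime of $S$, lying over $\fp$. The inclusion $R/\fp\subset S/\mathfrak q$ extends to an inclusion of absolute integral closures. Persistence follows from Sorite \ref{sor}\,(2).

If $R\subset S$ is finite, every map $R\to(R/\fp)^+$ factors through $S$. So the multiplier $1$ works for the elements of $IS\cap R$.

\subsubsection{Point \textup{(4)}}
Every prime contains a minimal prime, so we may assume that $R$ is a domain. Put $\underline x'=(x_1,\dots,x_{k-1})$, and suppose that $x_ku\in(\underline x')$. There is an exact sequence
\[
H^{k-1}(\underline x;C)\to H^{k-1}(\underline x';C)\xrightarrow{\ \pm x_k\ }H^{k-1}(\underline x';C).
\]
Its first term vanishes by Proposition \ref{CM}. So the class of $u$ in $H^{k-1}(\underline x';R)=R/(\underline x')$ dies in $H^{k-1}(\underline x';C)$. Proposition \ref{desc} gives $u\in(\underline x')^\diamond$.

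\subsubsection{Point \textup{(1)}}
Tight closure is persistent for finitely generated $\F_p$-algebras \cite[Th.~6.24]{HH4}. In a domain, $u\in I^*$ gives $c^{1/p^e}u\in IR^+$ for a fixed $c\ne0$, and $h(c^{1/p^e})=h(c)/p^e$. Hence $I^*\subset I^\diamond$.

Conversely, let $u\in I^\diamond$. Membership in $I^*$ can be tested modulo the minimal primes and after normalization. So by (3) we may assume that $R$ is a normal domain. We may also assume that it is not a field.

The ring $R$ has a completely stable test element \cite[Th.~6.2]{HH4}. So it suffices to show that $u\in(I\hat R_\fm)^*$ for every maximal ideal $\fm$. The ring $\hat R_\fm$ is a normal domain. A Rees valuation of $\fm$ extends to a Rees valuation of $\fm\hat R_\fm$, and then to a valuation $v$ of $(\hat R_\fm)^+\supset R^+$.

By $(\ast)$, elements of arbitrarily small valuation multiply $u$ into $I(\hat R_\fm)^+$. In a complete local domain of characteristic $p$, this condition characterizes tight closure \cite[Th.~3.1]{HH2}.

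\subsubsection{Point \textup{(2)}}
We may assume that $R$ is a regular domain and not a field. Let $u\in I^\diamond\setminus I$. Choose a maximal ideal $\fm\supset(I:u)$. Its residue field is finite, say of characteristic $p$. Let $B$ be the $p$-adic completion of $R^+_\fm$. By (B3), it is flat over $R$.

If $cu\in IR^+$, then $c\in(I:u)B\subset\fm B$. Since $B/p=R^+_\fm/p$ and $p\in\fm$, we get $c\in\fm R^+_\fm$. So $v(c)\ge1$ for every extension $v$ of the $\fm$-adic order. This contradicts $(\ast)$.

\subsubsection{Point \textup{(5)}}
To prove $I^\diamond\subset\overline I$, we may assume that $R$ is a normal domain and that $I\ne0$. Let $u\in I^\diamond$. By $(\ast)$, $v(u)\ge v(I)$ for every Rees valuation $v$ of $I$. Hence $u\in\overline I$.

Now let $u\in\overline{I^{s+k-1}}$. Integral dependence passes to quotients. So it suffices to show, when $R$ is a domain and $I\ne0$, that $u$ is negligible modulo $I^kR^+$. In characteristic $p$, this follows from (1) and the inclusion $\overline{I^{s+k-1}}\subset(I^k)^*$ of \cite[Th.~5.4]{HH1}.

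In characteristic zero, let $M=I\sO$ on the normalized blow-up of $I$. It is an invertible ideal, generated by the $s$ generators of $I$, and $u\in H^0(\fY,M^{s+k-1})$. For $j\ge s$, the Koszul complex
\[
0\to M^{j-s}\to\cdots\to(M^{j-2})^{\oplus\binom s2}\to(M^{j-1})^{\oplus s}\to M^j\to0
\]
is exact. By Corollary \ref{C}, all its terms have negligible higher cohomology on $\fY$. Therefore $H^0(\fY,M^j)/I\,H^0(\fY,M^{j-1})$ is negligible.

Apply this for $j=s+k-1,\dots,s$ in turn. It shows that $u$ is negligible modulo $I^kH^0(\fY,M^{s-1})$, which is contained in $I^kR^+$. This completes the proof of Theorem \ref{T1}.\qed

\subsection{Reduction modulo $p$.}
By (1) and (3), an element of $I^\diamond$ lies in the tight closure of $I(R/p)$ for \emph{every} prime number $p$. The converse fails, as the element $2$ and the ideal $(4)$ of $\Z$ show.

\begin{qn}\label{q}
\emph{Let $R$ be a finitely generated domain of characteristic zero. If $u$ is negligible modulo $IR^+$, does it lie in $I^\diamond$?}
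\end{qn}

In characteristic $p$ the answer is positive, by the proof of (1).

\section*{Index of symbols}

\noindent $\rho,\ h,\ I^\diamond$\dotfill\ref{aim}

\noindent $\vol$, (A1)--(A5)\dotfill\ref{facts}

\noindent $\fY$\dotfill\ref{aff}

\noindent $C,\ Q$, (B1)--(B3)\dotfill\ref{known}

\end{document}
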